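\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\DM}{\mathrm{DM_{gm}}}
\newcommand{\DMI}{\mathrm{DM^{I}_{gm}}}
\newcommand{\DMUT}{\mathrm{DM^{UT}_{gm}}}
\newcommand{\DMiso}{\mathrm{DM^{iso}_{gm}}}
\newcommand{\Fi}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\An}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\tr}{tr}

\title{\textsc{Isotropic localizations of geometric motives}}
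\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the isotropic localizations over all extensions of the base field form a conservative and Pic-injective family on the whole category of geometric motives with $\Fi_p$-coefficients. The family also detects weights and tensor nilpotence, and it covers the Balmer spectrum. De Clercq and Tanania obtained the first two properties for initial motives, using finitely generated extensions. We show that these extensions suffice on a larger subcategory, and that they do not suffice in general, even for Pic-injectivity: we construct an invertible motive of infinite order whose isotropic localization is trivial over every finitely generated extension.
\end{abstract}

\section{Introduction}

Let $k$ be a field and $p$ a prime different from its characteristic. Two basic problems about Voevodsky's category $\DM(k,\Fi_p)$ are to decide whether an object is zero, and whether an invertible object is the unit. A family of functors that reflects the first property is called conservative, and one that reflects the second is called Pic-injective.

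A natural candidate comes from Vishik's isotropic motives \cite{V1}. For each field extension $E/k$, one extends scalars to $E$ and then kills the motives of all $E$-varieties with no closed point of degree prime to $p$. This gives the isotropic localizations
$$L^{iso}_E:\DM(k,\Fi_p)\rightarrow \DMiso(E,\Fi_p).$$
The idea goes back to Bachmann \cite{B}, who constructed in this way a conservative and Pic-injective family on the subcategory generated by quadrics, for $p=2$. Recently, De Clercq and Tanania \cite[Theorem 3.12]{DT} obtained both properties, for every $p$, on the category $\DMI(k,\Fi_p)$ of initial motives. It is generated by the twists of the upper motives of geometrically split, geometrically irreducible varieties satisfying the nilpotence principle.

In these results $E$ runs over the finitely generated extensions of $k$, and some restriction on the motives is then unavoidable. Indeed, suppose that $k$ is flexible, that is, of the form $k_0(t_1,t_2,\dots)$. Then so are its finitely generated extensions, and Vishik observed that a non-zero motive may vanish isotropically over all of them \cite[Example 2.13]{V1}. His example leaves open the following.

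\begin{ques}
Is the family $\{L^{iso}_E\}$ conservative on all of $\DM(k,\Fi_p)$ if $E/k$ is allowed to be arbitrary? Is it Pic-injective there, either for arbitrary or for finitely generated extensions?
\end{ques}

Our main result is that, for arbitrary extensions, no hypothesis on the motives is needed.

\begin{thm}[Theorem \ref{main}]\label{A}
Let $E$ run over the extensions of $k$ of cardinality at most $\max(|k|,\aleph_0)$. Then the functor
$$\prod_{E/k}L^{iso}_E:\DM(k,\Fi_p)\rightarrow\prod_{E/k}\DMiso(E,\Fi_p)$$
is conservative and Pic-injective. Moreover, it detects Chow weights and tensor nilpotence of morphisms, and every point of the Balmer spectrum of $\DM(k,\Fi_p)$ comes from one of the factors.
\end{thm}

The proof in \cite{DT} relies on Krull--Schmidt decompositions into upper motives, which are not available here. Instead, we start from a non-zero morphism and enlarge the base field as far as possible without killing it. Over the resulting field, the morphism vanishes at every point of every anisotropic variety, and this forces it to survive the isotropic localization. The field is built by a tower in the style of Merkurjev \cite{M}. The passage from points to varieties follows the pattern of the nilpotence theorems of Rost \cite{R} and Thomason \cite{T}, and of the detection of weights over function fields by Bondarko and Sosnilo \cite{BS}. For Artin motives, a related statement is the conservativity of modular fixed points of Balmer and Gallauer \cite{BG}.

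The fields used in Theorem \ref{A} are not flexible, and their isotropic Chow motives need not be numerical motives. We call a Chow motive tame if, for it, the two notions differ only by nilpotents (Definition \ref{tame}). This condition lets us return to finitely generated extensions.

\begin{thm}[Theorem \ref{fg}]\label{B}
The isotropic localizations over finitely generated extensions are conservative and Pic-injective on the thick subcategory generated by the twists of all tame motives and of all upper motives with local endomorphism ring.
\end{thm}

This subcategory contains $\DMI(k,\Fi_p)$. It contains the tensor category generated by Artin motives and by projective homogeneous varieties of arbitrary type, which covers the case of the groups of \cite{DKQ} proposed in \cite[Section 1]{DT}. It also contains the motives of all curves of genus less than $p/2$.

Finally, we show that finitely generated extensions are not enough for either half of Theorem \ref{A}.

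\begin{thm}[Theorems \ref{counterpic} and \ref{countercons}]\label{C}
Let $p=2$.
\begin{enumerate}
\item For $k=\overline{\Fi}_3(t_1,t_2,\dots)$, there is an element of infinite order in $\Pic(\DM(k,\Fi_2))$ that $L^{iso}_E$ sends to the unit for every finitely generated $E/k$.
\item For $k$ flexible of characteristic zero, conservativity over finitely generated extensions already fails on the tensor triangulated subcategory generated by Artin motives and one geometrically rational surface.
\end{enumerate}
\end{thm}

The first example is built from quadratic Gauss sums over a supersingular elliptic curve. We do not know whether such an example exists in characteristic zero, or for odd $p$. The surface in the second example is geometrically split and satisfies the nilpotence principle \cite{G}.

\section{Preliminaries}

This section collects the conventions and the standard facts on which the proofs rely.

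We write $\Fi=\Fi_p$, both for the coefficients and for the unit motive, and $M\{j\}=M(j)[2j]$. The categories below do not change under purely inseparable extensions \cite[Proposition 8.1]{CD1}, and we tacitly pass to the perfect closure when speaking of Chow motives. The category $\DM(k,\Fi)$ is rigid, and it has the following properties \cite{CD1,CD2}.

\begin{itemize}
\item \emph{Continuity.} If $E$ is a filtered union of extensions $K/k$, then $\Hom(M_E,N_E)=\varinjlim_K\Hom(M_K,N_K)$. If $X$ is smooth and connected, then $\Hom(M_{k(X)},N_{k(X)})=\varinjlim_U\Hom(M\otimes M(U),N)$, where $U$ runs over the dense open subschemes of $X$.
\item \emph{Transfers.} Base change along a finite extension of degree prime to $p$ is faithful.
\item \emph{Gysin triangles.} Let $k$ be perfect and let $U$ be a dense open subscheme of a smooth scheme $X$. Then the cone of $M(U)\rightarrow M(X)$ is a finite iterated extension of motives $M(Z)\{c\}$, with $Z$ smooth and locally closed in $X\setminus U$.
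\end{itemize}

We use Bondarko's bounded weight structure on $\DM(k,\Fi)$, whose heart is the category of Chow motives \cite{Bo}. Our convention is that $P[n]$ has weight $n$ for $P$ in the heart, so there are no non-zero morphisms from weights $\leq 0$ to weights $\geq 1$. Duality exchanges weights $\geq n$ and weights $\leq -n$. The weight structure restricts to the thick subcategory generated by any set of Chow motives, and the heart there consists of the summands of their finite sums \cite[Lemma 18]{B}.

Let $M$ be an object of weights $\geq 0$ in a category with a weight structure. Weight decompositions give exact triangles
\begin{equation}\label{dec}
M'\rightarrow P\overset{x}{\rightarrow} M\rightarrow M'[1],\qquad Q\rightarrow M'\rightarrow M''\rightarrow Q[1],
\end{equation}
with $P$ and $Q$ in the heart, $M'$ of weights $\geq 0$ and $M''$ of weights $\geq 1$. Let $d:Q\rightarrow P$ be the composite. These data are preserved by $w$-exact functors.

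\begin{lem}\label{crit}
The following are equivalent: $M$ has weights $\geq 1$; $x=0$; $d$ is a split epimorphism.
\end{lem}
\begin{proof}
If $M$ has weights $\geq 1$, then $x=0$ by orthogonality. Conversely, if $x=0$, then $M$ is a retract of $M'[1]$. Moreover, $x=0$ if and only if $\id_P$ lifts to $M'$, and every morphism $P\rightarrow M'$ lifts to $Q$.
\end{proof}

For a non-empty set $S$ of morphisms in a tensor triangulated category, let $\Nil(S)$ be the class of objects $Y$ such that $s\otimes\id_Y=0$ for some $s\in S$. The next observation is well known.

\begin{lem}\label{nil}
If $S$ is closed under tensor products, then $\Nil(S)$ is a thick tensor ideal.
\end{lem}
\begin{proof}
Only extensions need an argument. Let $Y'\rightarrow Y\rightarrow Y''$ be exact, with $s'\otimes\id_{Y'}=0$ and $s''\otimes\id_{Y''}=0$, and let $A$ be the source of $s'$. Then $s'\otimes\id_Y$ factors through $A\otimes Y''$. Hence $s''\otimes s'\otimes\id_Y$ factors through $s''\otimes\id_{A\otimes Y''}=0$.
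\end{proof}

We turn to isotropic motives. A $k$-scheme of finite type is \emph{anisotropic} if the degrees of all its closed points are divisible by $p$. Let $\An(k)\subset\DM(k,\Fi)$ be the thick subcategory generated by the $M(X)\{j\}$ with $X$ smooth and anisotropic. The category $\mathrm{DM^{iso}}(k,\Fi)$ is the Verdier quotient of $\mathrm{DM}(k,\Fi)$ by the localizing ideal generated by $\An(k)$ \cite[Section 2]{V1}. By Neeman's theorem \cite{N}, its compact part $\DMiso(k,\Fi)$ is the idempotent completion of $\DM(k,\Fi)/\An(k)$. In particular, a morphism of geometric motives vanishes isotropically if and only if it factors through an object of $\An(k)$. We write $M^{iso}_E$ for $L^{iso}_E(M)$, and similarly for morphisms.

\begin{lem}\label{proj}
If $k$ is perfect, then $\An(k)$ is generated by the $M(Y)\{j\}$ with $Y$ smooth, projective and anisotropic.
\end{lem}
\begin{proof}
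Let $\An'$ be the thick subcategory they generate, and let $X$ be smooth, connected and anisotropic. We show that $M(X)\in\An'$ by induction on $\dim X$. By the Gysin triangles and induction, in this dimension membership in $\An'$ is unchanged on passing to a dense open subscheme. By Gabber's theorem on alterations \cite[Expos\'e X]{ILO}, after shrinking $X$ there is a finite flat morphism $V\rightarrow X$ of degree prime to $p$, with $V$ dense and open in a smooth projective $Y$. The scheme $V$ is anisotropic. So is $Y$, since every zero-cycle on $Y$ is rationally equivalent to one supported on $V$. Thus $M(V)\in\An'$, and $M(X)$ is a summand of $M(V)$.
\end{proof}

It follows that $\DMiso(k,\Fi)$ has a bounded weight structure for which $L^{iso}_k$ is $w$-exact and full on Chow motives; see \cite[Section 8.1]{Bo} and \cite[Proposition 5.7]{V2}. All the functors $L^{iso}_E$ are $w$-exact. We have $\End(\Fi^{iso})=\Fi$, because a composite $\Fi\rightarrow M(Y)\{j\}\rightarrow\Fi$ is the degree of a zero-cycle on $Y$.

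An endomorphism $\varphi$ of a Chow motive $P$ is \emph{numerically trivial} if $\tr(\varphi\psi)=0$ for all $\psi\in\End(P)$. This holds whenever $\varphi^{iso}=0$. The quotient of $\End(P)$ by the numerically trivial endomorphisms is finite-dimensional, since traces can be computed in mod $p$ \'etale cohomology.

Finally, a field is \emph{$p$-special} if the degree of each of its finite extensions is a power of $p$. A $p$-special extension of $k$ is perfect, and a scheme of finite type over it is anisotropic exactly when it has no rational point.

\section{Main results}

We begin with the fields over which motives will be detected. Set $\kappa=\max(|k|,\aleph_0)$.

\begin{dfn}
Let $S$ be a set of non-zero morphisms in $\DM(k,\Fi)$. An extension $E/k$ is \emph{$S$-faithful} if $s_E\neq 0$ for all $s\in S$. It is \emph{$S$-closed} if, in addition, every integral $E$-scheme of finite type with $S$-faithful function field has an $E$-point.
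\end{dfn}

\begin{lem}\label{closed}
There is an $S$-closed extension of cardinality at most $\kappa$. Every $S$-closed extension is $p$-special.
\end{lem}
\begin{proof}
Subextensions of $S$-faithful extensions are $S$-faithful. By continuity, so are unions of chains of $S$-faithful extensions.

Let $K$ be $S$-faithful with $|K|\leq\kappa$, and list the $K$-schemes of finite type, up to isomorphism, as $(Z_\alpha)_{\alpha<\kappa}$. We define a chain of fields starting from $K_0=K$. If $(Z_\alpha)_{K_\alpha}$ is integral with $S$-faithful function field, let $K_{\alpha+1}$ be this function field. Otherwise let $K_{\alpha+1}=K_\alpha$. At limit ordinals take unions. The field $K'=K_\kappa$ is $S$-faithful and $|K'|\leq\kappa$. Let $E$ be the union of the sequence $k\subset k'\subset k''\subset\cdots$.

Let $Z$ be an integral $E$-scheme of finite type with $E(Z)$ $S$-faithful. It descends to a term $K$ of the sequence, so $Z\cong(Z_\alpha)_E$ for some $\alpha$. Then $(Z_\alpha)_{K_\alpha}$ is integral, and its function field is $S$-faithful, being contained in $E(Z)$. Hence $Z_\alpha$ has a point over $K_{\alpha+1}\subset E$, and $E$ is $S$-closed.

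Now let $E$ be any $S$-closed extension. A finite extension $E'/E$ of degree prime to $p$ is $S$-faithful by transfers, so $\spec E'$ has an $E$-point and $E'=E$. Thus $E$ is perfect, and every finite Galois group over $E$ equals its Sylow $p$-subgroup.
\end{proof}

The next two propositions give conditions under which the morphisms in $S$ survive the isotropic localization over an $S$-closed field.

\begin{prop}\label{tensor}
Let $S$ be a non-empty set of non-zero morphisms that is closed under tensor products, and let $E$ be $S$-closed. Then $s^{iso}_E\neq 0$ for all $s\in S$.
\end{prop}
\begin{proof}
Let $S_E$ be the image of $S$ in $\DM(E,\Fi)$. We claim that $\An(E)\subset\Nil(S_E)$. By Lemma \ref{nil}, it suffices to treat $M(X)$ for $X$ smooth, connected and anisotropic, and we argue by induction on $\dim X$.

Since $X$ has no $E$-point, there is $s:A\rightarrow B$ in $S$ with $s_{E(X)}=0$. By continuity, there is a dense open $U\subset X$ with $s_E\otimes\pi_U=0$, where $\pi_U:M(U)\rightarrow\Fi$ is the structure morphism. Using the diagonal of $U$, we get
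$$s_E\otimes\id_{M(U)}=(s_E\otimes\pi_U\otimes\id_{M(U)})\circ(\id_{A_E}\otimes\Delta_U)=0.$$
So $M(U)\in\Nil(S_E)$. The subschemes of $X\setminus U$ are anisotropic of smaller dimension, and the Gysin triangles give $M(X)\in\Nil(S_E)$.

Suppose now that $t^{iso}_E=0$ for some $t\in S$. Then $t_E$ factors through some $Y\in\An(E)$. Choose $s\in S$ with $s_E\otimes\id_Y=0$. Then $(s\otimes t)_E=0$, which is impossible since $s\otimes t\in S$.
\end{proof}

The morphism $x$ in \eqref{dec} might be tensor nilpotent, so weights need a separate argument.

\begin{prop}\label{weight}
Let $x:P\rightarrow M$ be a non-zero morphism in $\DM(k,\Fi)$, where $P$ is a Chow motive and the cone of $x$ has weights $\geq 1$. If $E$ is $\{x\}$-closed, then $x^{iso}_E\neq 0$.
\end{prop}
\begin{proof}
Note that $M$ has weights $\geq 0$. We first show, by induction on $\dim X$, that
\begin{equation}\label{van}
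\Hom(M(X)\{j\},M_E)=0
\end{equation}
for all $j$ and all smooth anisotropic $E$-schemes $X$. We may assume that $X$ is connected. As $X$ has no $E$-point, $x_{E(X)}=0$. By Lemma \ref{crit}, $M_{E(X)}$ has weights $\geq 1$, so $\Hom(\Fi\{j\},M_{E(X)})=0$. By continuity, any morphism $M(X)\{j\}\rightarrow M_E$ vanishes on $M(U)\{j\}$ for some dense open $U$. It therefore factors through an iterated extension of motives $M(Z)\{j+c\}$, with $Z$ smooth and anisotropic of smaller dimension. By induction it is zero.

Suppose that $x^{iso}_E=0$, so that $x_E$ factors through some $Y\in\An(E)$. By Lemma \ref{proj}, the weight structure restricts to $\An(E)$. Hence there is an exact triangle $Y'\rightarrow Y\rightarrow Y''$, where $Y''$ has weights $\geq 1$ and $Y'$ is an iterated extension of objects $Q[-n]$, with $n\geq 0$ and $Q$ in the heart of $\An(E)$. Since $\Hom(P_E,Y'')=0$, the morphism $x_E$ factors through $Y'$. But $\Hom(Q[-n],M_E)$ vanishes for $n>0$ by orthogonality, and for $n=0$ by \eqref{van}. Thus $x_E=0$, a contradiction.
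\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $E$ run over the field $k$ and its $p$-special extensions of cardinality at most $\kappa$. Let $M$ be an object and $f$ a morphism of $\DM(k,\Fi)$.
\begin{enumerate}
\item If every $M^{iso}_E$ has weights $\geq n$ (respectively $\leq n$), then so does $M$.
\item If $M^{iso}_E\simeq 0$ for every $E$, then $M\simeq 0$.
\item If $M^{iso}_E\simeq\Fi^{iso}$ for every $E$, then $M\simeq\Fi$.
\item If every $f^{iso}_E$ is tensor nilpotent, then so is $f$.
\item Every prime ideal of $\DM(k,\Fi)$ is the preimage of a prime ideal of $\DMiso(E,\Fi)$ for some $E$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By duality, boundedness and shifting, it suffices to show that, if $M$ has weights $\geq 0$ and every $M^{iso}_E$ has weights $\geq 1$, then $M$ has weights $\geq 1$. Take $x$ as in \eqref{dec}. By Lemma \ref{crit}, $x^{iso}_E=0$ for every $E$. Lemma \ref{closed} and Proposition \ref{weight} give $x=0$, and Lemma \ref{crit} concludes.

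(2) By (1), $M$ has weights both $\leq 0$ and $\geq 1$, so $\id_M=0$.

(3) By (1), $M$ is a Chow motive. By fullness, an isomorphism $\Fi^{iso}\simeq M^{iso}_k$ and its inverse lift to morphisms $\Fi\rightarrow M\rightarrow\Fi$. Their composite is the identity, so $M\simeq\Fi\oplus N$. Since $\Fi^{iso}$ is indecomposable over every field, $N^{iso}_E\simeq 0$ for every $E$. Hence $N\simeq 0$ by (2).

(4) If $f$ is not tensor nilpotent, apply Lemma \ref{closed} and Proposition \ref{tensor} to $S=\{f^{\otimes n}\}_{n\geq 1}$.

(5) We adapt an argument of Balmer \cite{Ba2}. Let $\mathcal P$ be a prime ideal, and let $S$ consist of the morphisms whose source is not in $\mathcal P$ and whose cone is in $\mathcal P$. These are non-zero, and $S$ is closed under tensor products. Choose $E$ by Lemma \ref{closed} and set $\Phi=L^{iso}_E$.

Suppose that, for some $A\notin\mathcal P$, the object $\Phi(A)$ lies in the thick ideal generated by $\Phi(\mathcal P)$. Then it lies in the one generated by $\Phi(N)$ for a single $N\in\mathcal P$. Let $\xi:W\rightarrow\Fi$ be the fibre of the coevaluation $\Fi\rightarrow N\otimes N^\vee$. Then $\xi\in S$ and $\xi\otimes\id_N=0$. By Lemma \ref{nil}, $\Phi(\xi^{\otimes n}\otimes\id_A)=0$ for some $n$, which contradicts Proposition \ref{tensor}.

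So this ideal avoids the tensor multiplicative set $\{\Phi(A)\}_{A\notin\mathcal P}$. By \cite[Lemma 2.2]{Ba1}, it is contained in a prime ideal $\mathcal Q$ that also avoids this set, and then $\Phi^{-1}(\mathcal Q)=\mathcal P$.
\end{proof}

Next, we single out motives for which finitely generated extensions are enough.

\begin{dfn}\label{tame}
A Chow motive $P$ over $k$ is \emph{tame} if, for every $p$-special extension $E/k$, every numerically trivial endomorphism of $P_E$ becomes nilpotent on $P^{iso}_E$. An \emph{upper motive} is a summand $U$ of $M(Y)$, with $Y$ smooth, projective and connected, on which the structure morphism $M(Y)\rightarrow\Fi$ is non-zero.

We denote by $\DMUT(k,\Fi)$ the thick subcategory generated by the $P\{j\}$, where $P$ is either tame or an upper motive with local endomorphism ring.
\end{dfn}

The upper motives that generate $\DMI(k,\Fi)$ have local endomorphism rings, by \cite{K} (see \cite[Proposition 2.1]{DQ}). Hence $\DMI(k,\Fi)\subset\DMUT(k,\Fi)$. The following lemma provides tame motives.

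\begin{lem}\label{ex}
\begin{enumerate}
\item The Chow motives $P$ such that $P^{iso}_E$ is a finite sum of objects $\Fi^{iso}\{j\}$ for every $p$-special $E/k$ are tame. They form a rigid tensor category, which contains all Artin motives and the motives of all projective homogeneous varieties under reductive groups.
\item The motive of a smooth projective geometrically connected curve of genus $g<p/2$ is tame.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The finite sums of the $\Fi^{iso}\{j\}$ form a tensor category equivalent to finite-dimensional graded vector spaces, in which the trace pairing is non-degenerate. Together with fullness, this gives tameness. It also gives stability under sums, summands, duals and tensor products.

Let $E$ be $p$-special. Let $X$ be a smooth projective $E$-scheme with an action of a connected reductive group $G$, such that each geometric component is a quotient of $G$ by a parabolic subgroup. This includes finite \'etale schemes. We show by induction on $\dim X$ that $M(X)^{iso}$ has the required form, and we may assume that $X$ is connected. If $X(E)=\emptyset$, then $M(X)^{iso}\simeq 0$. Otherwise, either $X=\spec E$, or $X$ is the quotient of $G$ by a proper parabolic $E$-subgroup. In the latter case, this subgroup is attached to a cocharacter $\lambda$, which acts non-trivially on $X$. The fixed locus of $\lambda$ has smaller dimension, and is a scheme of the same kind for the centralizer of $\lambda$. By \cite[Section 3]{Br}, $M(X)$ is a sum of twists of the motives of its components, so induction applies.

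(2) Let $C$ be the curve and $J$ its Jacobian. We may assume that $C(E)\neq\emptyset$. Then $M(C_E)=\Fi\oplus h\oplus\Fi\{1\}$ with $\End(h)=\End(J_E)/p$, and all endomorphisms are triangular for this decomposition. So it suffices to show that a numerically trivial $\varphi\in\End(h)$ is nilpotent. All positive powers of $\varphi$ have trace zero on $J[p]$, which has dimension $2g<p$. By Newton's identities, $\varphi$ is nilpotent on $J[p]$, and $\End(J_E)/p$ acts faithfully on $J[p]$.
\end{proof}

Call a morphism of Chow motives $f:M\rightarrow N$ \emph{numerically split} if $\id_N-fs$ is numerically trivial for some $s:N\rightarrow M$. By fullness, this holds whenever $f^{iso}$ is a split epimorphism. The next proposition extends \cite[Proposition 3.8]{DT}, whose argument we follow for upper motives and for direct sums.

\begin{prop}\label{splitepi}
Let $f:M\rightarrow N$ be a morphism of Chow motives with $N\in\DMUT(k,\Fi)$. If $f_K$ is numerically split for every finitely generated $K/k$, then $f$ is a split epimorphism.
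\end{prop}
\begin{proof}
Consider the class of Chow motives $N$ for which the statement holds for all $M$ and $f$. It is closed under twists. It is closed under summands, as one sees by adding an identity morphism to $f$. It is also closed under sums. Indeed, let $f=(f_1,f_2):M\rightarrow N_1\oplus N_2$ satisfy the hypothesis, with $N_1$ and $N_2$ in the class. Then $f_2$ splits, so $M=M'\oplus N_2$ with $f_2$ the projection. A numerical section of $f_K$ maps $N_1$ into $M'$ modulo numerical equivalence. So $f_1|_{M'}$ satisfies the hypothesis and splits, and hence $f$ splits. It remains to treat the two kinds of generators.

Let $N$ be tame, and suppose that $f$ does not split. Then the morphism $x:N\rightarrow\mathrm{cone}(f)$ is non-zero, and its cone is $M[1]$. By Lemma \ref{closed} and Proposition \ref{weight}, there is a $p$-special $E/k$ with $x^{iso}_E\neq 0$, so that $f^{iso}_E$ does not split. By continuity and finite-dimensionality, there is a finitely generated subextension $K$ such that $\End(N_K)$ surjects onto $\End(N_E)$ modulo numerically trivial endomorphisms. Write $f_Ks=\id-\varphi$, with $\varphi$ numerically trivial over $K$. By the choice of $K$, the endomorphism $\varphi_E$ is still numerically trivial, so $\varphi^{iso}_E$ is nilpotent. Then $f^{iso}_Es^{iso}_E$ is invertible, a contradiction.

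Finally, let $N$ be an upper summand of $M(Y)$ with local endomorphism ring. Let $\iota:N\rightarrow M(Y)$ be the inclusion, $\rho$ the projection, $\pi:M(Y)\rightarrow\Fi$ the structure morphism, and $u=\pi\iota\neq 0$. As $\pi$ spans $\Hom(M(Y),\Fi)$, we have $u\rho=\pi$, and $u$ spans $\Hom(N,\Fi)$. The action on this line is a ring homomorphism $\End(N)\rightarrow\Fi$. By locality, any $\varphi\in\End(N)$ with $u\varphi=u$ is invertible.

Let $K=k(Y)$, let $\eta:\Fi\rightarrow M(Y)_K$ be the generic point, and let $s$ be a numerical section of $f_K$. Then $\alpha=s\rho\eta:\Fi\rightarrow M_K$ satisfies $uf\alpha=1$. Since $\Ch(Y\times X)\rightarrow\Ch(X_K)$ is surjective for every $X$, we have $\alpha=\beta_K\eta$ for some $\beta:M(Y)\rightarrow M$. Now $uf\beta$ is a multiple of $\pi$ taking the value $1$ on $\eta$, so $uf\beta=\pi$. Thus $uf\beta\iota=u$, the endomorphism $f\beta\iota$ is invertible, and $f$ splits.
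\end{proof}

In the following statement, an invertible object of $\DMUT(k,\Fi)$ means one whose inverse also lies in this subcategory.

\begin{thm}\label{fg}
The family $\{L^{iso}_K\}$, with $K/k$ finitely generated, is conservative and Pic-injective on $\DMUT(k,\Fi)$.
\end{thm}
\begin{proof}
Let $M\in\DMUT(k,\Fi)$ have weights $\geq 0$, and suppose that every $M^{iso}_K$ has weights $\geq 1$. Choose the triangles \eqref{dec} inside $\DMUT(k,\Fi)$. By Lemma \ref{crit}, every $d^{iso}_K$ splits. By Proposition \ref{splitepi}, $d$ splits, so $M$ has weights $\geq 1$. By boundedness, the family therefore detects lower bounds on weights, and in particular it is conservative.

Now let $M$ be invertible, with $M^{iso}_K\simeq\Fi^{iso}$ for all $K$. Then both $M$ and $M^\vee$ have weights $\geq 0$, so $M$ is a Chow motive. We conclude as in Theorem \ref{main}(3).
\end{proof}

\section{Counterexamples}

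We now show that Theorem \ref{fg} does not extend to all geometric motives. Until the final remarks, $p=2$.

We start with Pic-injectivity. The goal is a non-zero ring object $\Lambda$ in Chow motives that vanishes isotropically over flexible fields, and whose unit has invertible cone.

Let $k_0=\overline{\Fi}_3$, and let $C$ be the elliptic curve $y^3-y=x^2$ over $k_0$, with its automorphism $\tau(x,y)=(x,y+1)$. We have $1+\tau+\tau^2=0$ in $\End(C)$. The curve is supersingular, so the action on the Tate module identifies $\End(C)\otimes\Z_2$ with $M_2(\Z_2)$. Fix $\varepsilon\in\End(C)$ that reduces to an idempotent of rank one modulo $4$.

Let $B$ be a smooth connected $k_0$-scheme and $\alpha\in H^1(B,\mu_2)$. Twisting by $\alpha$, through the action of $\pm1$ on $C$, gives an elliptic scheme $C_\alpha\rightarrow B$. Its relative motive in $\mathrm{DM}(B,\Fi)$ splits as $\Fi\oplus h_\alpha\oplus\Fi\{1\}$, and the ring $\End(C)/2=M_2(\Fi)$ acts on $h_\alpha$. Let $L_\alpha$ be the image of $\varepsilon$ on $h_\alpha$, so that $h_\alpha\simeq L_\alpha\oplus L_\alpha$. This construction commutes with pullback. We write $L$ for $L_0$.

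The first lemma is a motivic form of the classical fact that quadratic Gauss sums define a character of the Witt group \cite{W}.

\begin{lem}\label{gauss}
We have $L_\alpha\otimes L_\alpha\simeq\Fi\{1\}$. If $B$ is a power of $C$, then $L_\alpha\otimes L_\beta\simeq L_{\alpha+\beta}\otimes L$ for all $\alpha$ and $\beta$.
\end{lem}
\begin{proof}
We may extend coefficients to $\Fi_4$. Indeed, if two objects become isomorphic and invertible over $\Fi_4$, then there is exactly one non-zero morphism between them over $\Fi_2$, and it is an isomorphism. We use the six operations of \cite{CD1}.

Fix a non-trivial character $\psi:\Z/3\rightarrow\Fi_4^\times$. Let $\mathcal L$ be the $\psi$-part of the direct image of the unit under the Artin--Schreier cover $y\mapsto y^3-y$ of $\mathbb A^1$. As usual, the pullback of $\mathcal L$ along the addition is $\mathcal L\boxtimes\mathcal L$. Its direct image with compact support to the point is zero, because translations act trivially on the compactly supported motive of $\mathbb A^1$. For a vector bundle $\pi:V\rightarrow B$ with a non-degenerate quadratic form $q:V\rightarrow\mathbb A^1$, set
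$$G(V)=\pi_!\,q^*\mathcal L\in\mathrm{DM}(B,\Fi_4).$$
By the K\"unneth formula, $G(V\perp V')\simeq G(V)\otimes G(V')$.

Suppose that $V$ has a Lagrangian subbundle $W$ of rank $m$, and let $r:V\rightarrow V/W$ be the projection. Away from the zero section, $q$ is a non-constant affine function on the fibres of $r$, so it can locally be taken as a fibre coordinate. Hence $r_!q^*\mathcal L$ vanishes there. Over the zero section we have $q=0$. By localization and base change, $G(V)\simeq\Fi_4\{-m\}$. By multiplicativity, the same formula holds for every $V$ of rank $2m$ whose class in the Witt group of $B$ is zero.

Let $V_\alpha$ be the quadratic line bundle classified by $\alpha$. The subscheme of $V_\alpha\times\mathbb A^1$ given by $y^3-y=q(x)$ is the complement of the zero section in $C_\alpha$. Therefore $G(V_\alpha)\{1\}$ is one of the two eigen-summands of $\tau$ on $h_\alpha$. All idempotents of rank one in $M_2(\Fi_4)$ are conjugate, so $G(V_\alpha)\{1\}\simeq L_\alpha$. Since $-1$ is a square, $V_\alpha\perp V_\alpha$ has a Lagrangian, and the first assertion follows.

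For the second, fix a non-zero $a\in H^1(C,\mu_2)$. Every class in $H^1(C^n,\mu_2)$ is the pullback of $a$ along a homomorphism $C^n\rightarrow C$, because $\End(C)/2=M_2(\Fi)$. So we may assume that $B=C\times C$. Generically,
$$V=V_0\perp V_\alpha\perp V_\beta\perp V_{\alpha+\beta}$$
is the norm form of a quaternion algebra, whose class is the image of $\alpha\cup\beta$ in $\mathrm{Br}(B)[2]$. This group is zero, since $B$ is an abelian surface of Picard number $6$ over an algebraically closed field. So $V$ is generically hyperbolic. The Witt group of a smooth connected surface in characteristic different from $2$ injects into that of its function field \cite[Section 10]{BW}. Hence $G(V)\simeq\Fi_4\{-2\}$, that is, $L\otimes L_\alpha\otimes L_\beta\otimes L_{\alpha+\beta}\simeq\Fi_4\{2\}$. We conclude by the first assertion.
\end{proof}

Let $a\in H^1(C,\mu_2)$ be the non-zero class with $\varepsilon^*a=a$, and let $\widetilde C\rightarrow C$ be the corresponding double cover. The total space of $C_a\rightarrow C$ is the smooth projective surface $X=(\widetilde C\times C)/\mu_2$, on which $\tau$ acts through the second factor. Let $T$ be the summand of $M(X)$ cut out by the idempotent $\tau+\tau^2$. This is the image of $h_a$ under $f_\#$, where $f:C\rightarrow\spec k_0$ is the structure morphism.

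\begin{prop}\label{ring}
There is a commutative monoid $\Lambda$ in Chow motives over $k_0$, with unit $e:\Fi\rightarrow\Lambda$, such that:
\begin{enumerate}
\item $T\simeq(\Lambda\otimes L\oplus\Lambda\{1\})^{\oplus 2}$;
\item the cone $D$ of $e$ is invertible, and $\Lambda\otimes D\simeq\Lambda\otimes L$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the category of pairs $(A,\alpha)$, where $A$ is a power of $C$ and $\alpha\in H^1(A,\mu_2)$. A morphism $(A,\alpha)\rightarrow(A',\alpha')$ is a homomorphism $g$ with $g^*\alpha'=\alpha$. This category is symmetric monoidal for
$$(A,\alpha)\otimes(A',\alpha')=(A\times A',\mathrm{pr}_1^*\alpha+\mathrm{pr}_2^*\alpha').$$
Set $K_\alpha=L_\alpha\otimes L^{-1}$. By Lemma \ref{gauss}, there are isomorphisms $g^*K_{\alpha'}\simeq K_\alpha$ and $K_{\alpha+\beta}\simeq K_\alpha\otimes K_\beta$. They are unique, since the endomorphism ring of an invertible object of $\mathrm{DM}(A,\Fi)$ is $\Fi_2$. In particular, they satisfy all coherence conditions. Hence
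$$M(A,\alpha)=(A\rightarrow\spec k_0)_\#K_\alpha$$
is a symmetric monoidal functor, which for $\alpha=0$ is the usual motive. Its values are Chow motives, because $M(A,\alpha)\otimes L$ is a summand of the motive of $C_\alpha$.

We claim that $M(g)$ depends only on $g$ modulo $4$. An endomorphism $v$ of $C$ acts on $M(C)=\Fi\oplus h_0\oplus\Fi\{1\}$ as $(1,v,\deg v)$. So the multiplications by $2$ and by $0$ induce the same endomorphism of $M(C)$, and hence of $M(A)$. Now $g+4g'$ is the composite
$$(A,\alpha)\xrightarrow{\ \Delta\ }(A,\alpha)\otimes(A,0)\xrightarrow{\ 1\times 2\ }(A,\alpha)\otimes(A,0)\xrightarrow{\ (g,\,2g')\ }(A',\alpha').$$
Replacing $1\times 2$ by $1\times 0$ turns this composite into $g$, which proves the claim.

Addition makes $(C,a)$ a commutative monoid, so $P=M(C,a)$ is one as well. By the claim, $M(\varepsilon)$ is an idempotent endomorphism of this monoid. Let $\Lambda$ be its image. Set $\varepsilon'=1-\varepsilon$. On $M(C,0)$, the image of $M(\varepsilon)$ is $\Fi\oplus L$, and that of $M(\varepsilon')$ is isomorphic to $\Fi\oplus L$.

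(1) The formulas $z\mapsto(\varepsilon z,\varepsilon'z)$ and $(z,z')\mapsto\varepsilon z+\varepsilon'z'$ define morphisms between $(C,a)$ and $(C,a)\otimes(C,0)$. Modulo $4$, their composites are the identity and $\varepsilon\times\varepsilon'$. Hence $P\simeq\Lambda\otimes(\Fi\oplus L)$. The assertion follows, since $T\simeq(P\otimes L)^{\oplus 2}$ and $L\otimes L\simeq\Fi\{1\}$.

(2) The shear $(z,z')\mapsto(z+z',z')$ is an isomorphism $(C,a)\otimes(C,a)\rightarrow(C,a)\otimes(C,0)$. It commutes with $\varepsilon\times\varepsilon$ and with translations in the first variable, and it fixes $C\times 0$. So it induces an isomorphism of $\Lambda$-modules
$$\Lambda\otimes\Lambda\simeq\Lambda\otimes(\Fi\oplus L),$$
under which $\id_\Lambda\otimes e$ becomes the inclusion of the first summand. The $\Lambda$-linear composite $\Lambda\otimes L\rightarrow\Lambda\otimes\Lambda\rightarrow\Lambda\otimes D$ is therefore an isomorphism.

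Let $Z$ be the cone of the evaluation $D^\vee\otimes D\rightarrow\Fi$. The functor $\Lambda\otimes-$ to free $\Lambda$-modules is symmetric monoidal, and it sends $D$ to an invertible object. So it sends the evaluation to an isomorphism, and $\Lambda\otimes Z\simeq 0$. On the other hand, $D\simeq\Fi[1]$ modulo the thick tensor ideal generated by $\Lambda$, so $Z$ lies in this ideal. Hence $Z\otimes Z\simeq 0$. As $Z$ is a summand of $Z\otimes Z^\vee\otimes Z$, it is zero.
\end{proof}

It remains to see that $\Lambda$ vanishes isotropically. For this we use Vishik's argument with generic hyperplane sections \cite{V1}. We give the details, since the characteristic here is positive.

\begin{thm}\label{counterpic}
Let $k=k_0(t_1,t_2,\dots)$ and $M=D_k[-1]$. Then $M$ has infinite order in $\Pic(\DM(k,\Fi_2))$, and $M^{iso}_E\simeq\Fi^{iso}$ for every finitely generated $E/k$.
\end{thm}
\begin{proof}
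The fibration $X\rightarrow C$ has a section, and its monodromy is trivial modulo $2$. So $H^1(X,\Fi)$ surjects onto $H^1$ of a fibre, on which $\tau+\tau^2$ is the identity. Thus $T$ has non-zero \'etale cohomology, and $\Lambda_k\not\simeq 0$. For $n\geq 1$, the object $\Lambda_k\otimes M^{\otimes n}\simeq(\Lambda\otimes L^{\otimes n})_k[-n]$ has weight $-n$, so it is not isomorphic to $\Lambda_k$. Hence $M$ has infinite order.

By Proposition \ref{ring}(1), the composite
$$\delta:\Fi\{1\}\xrightarrow{e\{1\}}\Lambda\{1\}\rightarrow T\rightarrow M(X)$$
is a class in $\Pic(X)/2$ with $\delta=(\tau+\tau^2)\delta$. Represent it by a very ample divisor $H$. The deck transformation of $\widetilde C$ is a translation, so
$$H^*(X,\Q_2)=H^*(\widetilde C,\Q_2)\otimes H^{\mathrm{even}}(C,\Q_2),$$
and $\tau$ acts trivially on this space. Thus, for every divisor $H'$ on $X$, over any extension of $k_0$,
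$$H\cdot H'\equiv(\tau H+\tau^2H)\cdot H'=2H\cdot H'\equiv 0\pmod 2.$$

Let $E/k$ be finitely generated. Then $E$ is purely transcendental of infinite degree over a subfield containing $k_0$. So we can identify $E$ with the function field of the linear system $|H|_{E_1}$, for some subfield $E_1\supset k_0$. Let $Y\subset X_E$ be the generic member, which is a smooth projective curve. The universal member is a projective bundle over $X_{E_1}$, so its Picard group is generated by $\Pic(X_{E_1})$ and the hyperplane class of $|H|$. It follows that $\Pic(X_{E_1})\rightarrow\Pic(Y)$ is surjective. Hence all divisors on $Y$ have even degree, and $Y$ is anisotropic.

The morphism $\delta_E=[Y]$ factors through $M(Y)$, so $e^{iso}_E=0$. A monoid with zero unit is zero, so $\Lambda^{iso}_E\simeq 0$ and $M^{iso}_E\simeq\Fi^{iso}$.
\end{proof}

We now turn to conservativity for geometrically split varieties. Let $k=k_0(t_1,t_2,\dots)$, where $k_0$ is now any field of characteristic zero. Let $X\subset\mathbb P^1\times\mathbb P^2$ be the surface
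$$(u-t_1v)(u-t_2v)\,x^2-(u-t_3v)(u-t_4v)\,y^2+(u-t_5v)(u-t_6v)\,z^2=0.$$
It is a smooth conic bundle over $\mathbb P^1$ with six singular fibres. It has a rational point over $v=0$, so $M(X)=\Fi\oplus N\oplus\Fi\{2\}$, and $N$ becomes $\Fi\{1\}^{\oplus 8}$ over $\overline k$.

The two lines over $t_i$ are defined over $k(\sqrt{d_i})$, with $d_i=\pm\prod_j(t_i-t_j)$. Here $j$ runs over the four indices outside the pair $\{1,2\}$, $\{3,4\}$ or $\{5,6\}$ containing $i$. Let $\Gamma$ be the Galois group of $k(\sqrt{d_1},\dots,\sqrt{d_6})/k$, and let $\chi_i$ be the character given by $d_i$. The valuations at the $t_i-t_j$ show that no non-empty product of at most five distinct $\chi_i$ is trivial.

Let $\Pi=\Pic(X_{\overline k})$, a unimodular lattice of rank $8$. Let $c$ be the class of a fibre, $\omega$ the canonical class, $\ell_i$ one of the lines over $t_i$, and $e_i=2\ell_i-c$. The class $c$ is primitive, $c^2=0$, $c\cdot\omega=-2$ and $\omega^2=2$. The vectors $c,\omega,e_1,\dots,e_6$ form a basis of $\Pi\otimes\Q$. The Galois group fixes $c$ and $\omega$, and acts on $e_i$ by $\chi_i$.

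\begin{lem}\label{lattice}
\begin{enumerate}
\item Every $\theta\in\End_\Gamma(\Pi)$ has even trace.
\item Let $\Gamma'\subset\Gamma$ have index two, let $\gamma\notin\Gamma'$, and let $\theta=\theta'+\gamma\theta'\gamma^{-1}$ with $\theta'\in\End_{\Gamma'}(\Pi)$. Then $\theta(c)\in 2\Pi$.
\end{enumerate}
\end{lem}
\begin{proof}
For $\theta\in\End_\Gamma(\Pi)$ we have $\theta(e_i)=\theta_ie_i$ with $\theta_i\in\Z$, and so
\begin{equation}\label{cong}
\theta(c)\equiv\theta_ic\pmod{2\Pi}.
\end{equation}
In particular, all the $\theta_i$ have the same parity. The adjoint $\theta^*$ is equivariant too, with the same $\theta_i$.

(1) An invariant class is orthogonal to $e_i$, so its product with $c$ is even. Therefore $c,\omega$ is a basis of $\Pi^\Gamma$. By \eqref{cong}, the coefficient of $c$ in $\theta(c)$ is congruent to $\theta_1$, and $\theta^*(c)=rc+s\omega$ with $r\equiv\theta_1$ and $s$ even. Since $\theta(\omega)\cdot c=\omega\cdot\theta^*(c)=-2r+2s$, the coefficient of $\omega$ in $\theta(\omega)$ is $r-s\equiv\theta_1$. Hence $\tr\theta\equiv 8\theta_1\equiv 0\pmod 2$.

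(2) Put $\chi_0=1$. At most one pair among $\chi_0,\dots,\chi_6$ can agree on $\Gamma'$, since two such pairs would give a trivial product of at most four of $\chi_1,\dots,\chi_6$. So, for some $i\geq 1$, the line $\Q e_i$ is an isotypic component for $\Gamma'$. Then $\theta'(e_i)=be_i$ with $b\in\Z$. Thus $\theta_i=2b$, and we conclude by \eqref{cong}.
\end{proof}

For a non-trivial character $\chi$ of $\Gamma$, let $k_\chi$ be the corresponding quadratic field and $A_\chi=M(\spec k_\chi)$. The transfer $\Fi\rightarrow A_\chi$ and the projection $A_\chi\rightarrow\Fi$ compose to zero. Let $R_\chi$ be the cone of the induced morphism $\mathrm{cone}(\Fi\rightarrow A_\chi)\rightarrow\Fi$. Its weight complex is $\Fi\rightarrow A_\chi\rightarrow\Fi$, and it vanishes over $k_\chi$.

\begin{thm}\label{countercons}
The motive $M=N\otimes\bigotimes_{\chi\neq 1}R_\chi$ is non-zero, and $M^{iso}_E\simeq 0$ for every finitely generated $E/k$.
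\end{thm}
\begin{proof}
The weight complex functor is monoidal \cite{A}, so the weight complex of $M$ ends with $\bigoplus_\chi N\otimes A_\chi\rightarrow N$. If $M\simeq 0$, this morphism splits, so $\id_N$ is a sum of norms of correspondences defined over the fields $k_\chi$. Lift these to integral correspondences and let them act on $\Pi$. By Lemma \ref{lattice}(2), we get $c\in 2\Pi$, which is false.

Let $E/k$ be finitely generated. If $E$ contains some $k_\chi$, then $M_E\simeq 0$. Otherwise, the absolute Galois group of $E$ surjects onto $\Gamma$. Every endomorphism of $N_E$ then lifts to an integral correspondence that acts $\Gamma$-equivariantly on $\Pi$, and its trace is the trace on $\Pi/2$. By Lemma \ref{lattice}(1), the identity of $N_E$ is numerically trivial. Over a flexible field of characteristic zero, such as $E$, isotropic and numerical Chow groups with $\Fi_p$-coefficients coincide \cite[Theorem 1.2]{V2}. Hence $N^{iso}_E\simeq 0$.
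\end{proof}

We close with two remarks showing that the remaining hypotheses of Theorem \ref{main} are needed. Here $p$ is again arbitrary.

\begin{rem}
The bound $\kappa$ cannot be lowered, by the following variant of \cite[Example 2.13]{V1}. Let $k=\Q(t_i:i\in I)$ with $I$ infinite. Every extension of $k$ generated by fewer than $|I|=\kappa$ elements is flexible. Take a curve $y^2=g(x)$ over $\Q$, where $g$ has degree $2p+1$ and Galois group $S_{2p+1}$. Its Jacobian has geometric endomorphism ring $\Z$ \cite{Z}. So the middle summand $h$ of its motive has endomorphism ring $\Fi$ over every extension, and $\tr(\id_h)=-2p=0$. By \cite[Theorem 1.2]{V2}, $h^{iso}_E\simeq 0$ for every flexible $E/k$.
\end{rem}

\begin{rem}
Theorem \ref{main}(2) fails for non-geometric motives. Let $k=k_0(t_1,t_2,\dots)$, with $-1$ a square in $k_0$. The class $\{t_i\}:\Fi\rightarrow\Fi(1)[1]$ vanishes isotropically over every $E/k$. Indeed, either $t_i$ is a $p$-th power in $E$, or its class is a norm from the anisotropic scheme $\spec E(t_i^{1/p})$. So all the functors $L^{iso}_E$ kill the homotopy colimit of
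$$\Fi\xrightarrow{\{t_1\}}\Fi(1)[1]\xrightarrow{\{t_2\}}\Fi(2)[2]\rightarrow\cdots.$$
This colimit is non-zero, because the symbols $\{t_1,\dots,t_n\}$ are non-zero modulo $p$.
\end{rem}

\end{document}
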